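\documentclass[12pt,leqno]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\newtheorem{theorem}{{\sc Theorem}}
\newtheorem{lemma}{Lemma}

\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\def\PP{\mathbb{P}}
\def\EE{\mathbb{E}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\vv}[1]{{\mathbf{#1}}}
\newcommand{\ve}{\varepsilon}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\diag}{\operatorname{diag}}
\newcounter{mysection}
\newcommand{\mysection}[1]{\refstepcounter{mysection}\par\bigskip{\bf\arabic{mysection}.\,\,#1.} }

\begin{document}

\begin{center}
{\large\bf On a question of D.~Dolgopyat and B.~Fayad: the central
limit theorem for Diophantine approximation on manifolds}%
\footnote{{\it Key words and phrases}\/: Diophantine approximation on
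manifolds, central limit theorem, shrinking targets, Siegel
transform\par {\ \ 2020 \it Mathematics Subject Classification}\/:
11J83, 11K60, 37A17, 60F17}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\mysection{Introduction}
The following notation is used throughout. We write $\#S$ for the
cardinality of a set $S$, $|S|$ for its Lebesgue measure and
$\|\cdot\|$ for the supremum norm. The relation $A\ll B$ stands for
$A=O(B)$, and $A\asymp B$ for $A\ll B\ll A$. An integer $n\ge2$ and a
number $c>0$ are fixed. Let $U\subset\RR^m$ be open. A $C^\infty$ map
$\vv f:U\to\RR^n$ is {\sl non-degenerate at a point}\/ if its partial
derivatives of positive order at that point span $\RR^n$. It is {\sl
non-degenerate}\/ if this holds at almost every point of $U$.

\smallskip

{\bf The number of approximations.}
For $\vv y,\theta\in\RR^n$ and $T\ge1$ put
\begin{align*}
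N_1(T)&=\#\{(q,\vv p)\in\ZZ^{1+n}:1\le q<T,\ \|q\vv y-\vv p\|<cq^{-1/n}\},\\
N_2(T)&=\tfrac12\#\{(a_0,\vv a)\in\ZZ^{1+n}:1\le\|\vv a\|<T,\
|a_0+\vv a\cdot\vv y|<c\|\vv a\|^{-n}\},\\
N_3(T)&=\#\{(q,\vv p)\in\ZZ^{1+n}:1\le q<T,\ \|q\vv y+\theta-\vv p\|<cq^{-1/n}\}.
\end{align*}
These functions count simultaneous approximations, dual
approximations up to sign, and visits of an orbit of a toral
translation to shrinking targets. Define
$$
M_1=M_3=(2c)^n,\qquad M_2=2^nnc,\qquad \rho=\frac{2\zeta(n)}{\zeta(n+1)}-1,
$$
$$
\sigma_1^2=\rho M_1,\qquad \sigma_2^2=\rho M_2,\qquad \sigma_3^2=M_3.
$$
By the work of W.~Schmidt \cite{Schmidt}, $N_\nu(T)\sim M_\nu\log T$
for almost all $\vv y\in\RR^n$. D.~Dolgopyat, B.~Fayad and
I.~Vinogradov \cite{DFV} proved that such counting functions are
asymptotically normal when $\vv y$ and $\theta$ are uniformly
distributed in the unit cube. M.~Bj\"orklund and A.~Gorodnik
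\cite{BG} extended the homogeneous result to weighted inequalities.
For further developments see \cite{AG,ADG,Li}.

\smallskip

{\bf The question of Dolgopyat and Fayad.}
In \cite[Question~27]{DF} it is asked whether the limit theorems for
shrinking targets remain true when $\vv y$ is drawn from a proper
submanifold, for example from the curve $(x,x^2,\dots,x^n)$.

For non-degenerate manifolds the zero--one laws are known. Following
the theorem of D.~Kleinbock and G.~Margulis \cite{KM}, the dual case
was settled in \cite{Ber02,BKM,BBKM} and the simultaneous case in a
series of papers including \cite{Ber12,BY,BDY}. N.~Shah \cite{Shah}
and N.~Shah and P.~Yang \cite{SY} proved that the associated lattices
become equidistributed, and O.~Solan and A.~Wieser \cite{SW} proved a
pointwise ergodic theorem on analytic curves. These equidistribution
results give no rate of convergence, whereas the proofs in
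\cite{DFV,BG} depend on exponential rates. Rates are available for
planar curves, see \cite{DJ}, but to our knowledge no central limit
theorem for $N_\nu$ has been proved on a non-degenerate manifold of
positive codimension. Our main result gives one on all of them, with
the same constants as in $\RR^n$.

\begin{theorem}\label{th1}
Let $\vv f:U\to\RR^n$ be a non-degenerate $C^\infty$ map. Let $\vv
y=\vv f(\vv x)$, where $\vv x$ is a random point of $U$ with an
absolutely continuous distribution, and let $\theta$ be independent
of $\vv x$ and uniformly distributed in $[0,1]^n$. Then for
$\nu=1,2,3$ and every $\xi\in\RR$
$$
\lim_{T\to\infty}\PP\Big(\frac{N_\nu(T)-M_\nu\log T}{\sigma_\nu\sqrt{\log T}}<\xi\Big)
=\frac1{\sqrt{2\pi}}\int_{-\infty}^\xi e^{-v^2/2}\,dv .
$$
Moreover, the random functions
$$
\tau\mapsto\frac{N_\nu(T^\tau)-M_\nu\tau\log T}{\sigma_\nu\sqrt{\log T}}\qquad(0\le\tau\le1)
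$$
converge in distribution in the Skorokhod space $D[0,1]$ to the
standard Brownian motion.
\end{theorem}

Some condition on the manifold is necessary, since $N_2(T)\gg T$ at
every point of a rational hyperplane. The proof also yields an almost
everywhere bound for the error.

\begin{theorem}\label{th2}
Let $\vv f$ be as in Theorem~\ref{th1} and let $\theta\in\RR^n$ be
arbitrary. Then for $\nu=1,2,3$ and almost all $\vv x\in U$ the point
$\vv y=\vv f(\vv x)$ satisfies
$$
N_\nu(T)=M_\nu\log T+o\big(\sqrt{\log T\,\log\log T}\,\big).
$$
\end{theorem}

For $\nu=1,2$ the error is $O(\sqrt{\log T})$ only on a set of measure
zero. Indeed, Theorem~\ref{th1} applies to a point $\vv x$ chosen
uniformly in any set of finite positive measure.

We approximate the counting function by a martingale, following
M.~Gordin \cite{Gordin}; martingale methods are also the basis of
\cite{DFV}. On a curve the necessary conditional mean values can be
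computed by the geometry of numbers (Section~\ref{sbig}).
Equidistribution is then needed only to identify the variance, and
for this no rate is required. The other ingredient is a bound for a
moment of order greater than two (Section~\ref{smany}). For odd $n$
this bound rests on a non-divergence estimate in the exterior square
of the lattice (Section~\ref{ssmall}).

\mysection{Reduction of Theorems~\ref{th1} and \ref{th2}}\label{sred}
We first pass to curves by a version of the slicing of A.~Pyartli
\cite{Pyartli}. Suppose that the derivatives of $\vv f$ at $\vv x_0$
of orders $1,\dots,l$ span $\RR^n$. Take an integer $b>l(l+1)^m$ and
put
$$
\vv c(v)=(v^{b+(l+1)},v^{b+(l+1)^2},\dots,v^{b+(l+1)^m}).
$$
This substitution takes the monomials of degree at most $l$ to
distinct powers of $v$ with exponents less than $(l+1)b$. It takes
all other monomials to higher powers. Hence the Taylor series at
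$v=0$ of the $n$ coordinates of $\frac{d}{dv}\vv f(\vv x_0+\vv c(v))$
are linearly independent, and their Wronskian is a non-zero power
series. Some derivative of the Wronskian is therefore non-zero at
$v=0$. By continuity and Rolle's theorem, there is a $v_0>0$ such that
for every $\vv x'$ near $\vv x_0$ the corresponding Wronskian of the
curve $v\mapsto\vv f(\vv x'+\vv c(v))$ has finitely many zeros in
$(0,v_0)$.

Let $\vv x$ have a density supported near $\vv x_0$, and let $v$ be
independent of $\vv x$ and uniform in $(0,v_0)$, with $v_0$ small. Put
$\vv x'=\vv x-\vv c(v)$. Conditionally on $\vv x'$, the variable $v$
has a density and $\vv y=\vv f(\vv x'+\vv c(v))$. The conclusions of
both theorems are preserved under mixtures of distributions, by the
theorems of Lebesgue and Fubini. So it is enough to treat curves with
non-vanishing Wronskian.

Locally one of the coordinates of such a curve can be taken as the
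parameter. Also, every density is an $L^1$ limit of linear
combinations of indicators of dyadic intervals. After permuting the
coordinates we may thus assume that $x$ is uniformly distributed in a
closed dyadic interval $I$, that $\vv f$ is $C^\infty$ near $I$, and
that
\begin{equation}\label{curve}
f_1(x)=x,\qquad \det\big(\vv f'(x),\dots,\vv f^{(n)}(x)\big)\ne0\qquad(x\in I).
\end{equation}

Until Section~\ref{svar} the shift $\theta$ is fixed, and $\PP$ and
$\EE$ refer to the normalised Lebesgue measure on $I$. The dyadic
intervals of length $2^{-k}$ partition $I$ into {\sl cells of level}\/
$k$, and $\EE_k$ denotes averaging over these cells. The letters
$k,s,t$ denote non-negative integers. The letters $\beta$ and $\kappa$
denote small positive constants, which may be decreased as we go on.
No constant depends on $x$, $t$ or $\theta$.

\smallskip

We now pass to lattices. Put $d=n+1$, write points of $\RR^d$ as
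$z=(z_0,\vv z)=(z_0,z_1,\dots,z_n)$, and let $e_0,\dots,e_n$ be the
standard basis. Define
$$
g_t=\diag(2^{nt/d},2^{-t/d},\dots,2^{-t/d}),\qquad
u(\vv y)z=(z_0+\vv y\cdot\vv z,\vv z),
$$
$$
\Lambda_t(x)=g_tu(\vv f(x))\ZZ^d .
$$
For a unimodular lattice $\Lambda$ let $\Lambda^*$ be its dual,
$\lambda_1\le\dots\le\lambda_d$ its successive minima, and
$$
\alpha(\Lambda)=\max_{0\le r\le n}(\lambda_1\cdots\lambda_r)^{-1}.
$$
We use the following standard facts (see \cite{Cassels}). First,
\begin{equation}\label{mink}
\lambda_1(\Lambda)\cdots\lambda_d(\Lambda)\asymp1,\qquad
\lambda_i(\Lambda)\lambda_{d+1-i}(\Lambda^*)\asymp1 .
\end{equation}
Second, any translate of $\Lambda$ or of $\Lambda^*$ has
$\ll\alpha(\Lambda)$ points in a fixed bounded set.

In the {\sl dual case}\/ $\nu=2$ put $\Gamma_t(x)=\Lambda_t(x)$ and
$$
A=\{z:1\le\|\vv z\|<2^{1/d},\ |z_0|<c\|\vv z\|^{-n}\}.
$$
In the {\sl simultaneous case}\/ $\nu=1,3$ put
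$$
\Gamma_t(x)=\big\{\big(2^{-nt/d}q,\ 2^{t/d}(\vv p-\theta-q\vv f(x))\big):(q,\vv p)\in\ZZ^d\big\},
$$
$$
A=\{z:1\le z_0<2^{n/d},\ \|\vv z\|<cz_0^{-1/n}\},
$$
where $\theta=0$ if $\nu=1$. Here $\Gamma_t(x)$ is a translate of
$\Lambda_t(x)^*$. In both cases the $\ve$-neighbourhood of $\partial
A$ has measure $\ll\ve$ for $\ve\le1$. Let
$$
X_k(x)=\#(A\cap\Gamma_k(x)).
$$
Then
\begin{equation}\label{dani}
\sum_{k=0}^{K-1}X_k=
\begin{cases}
N_\nu(2^{nK/d})&\text{if }\nu=1,3,\\
2N_2(2^{K/d})&\text{if }\nu=2,
\end{cases}
\end{equation}
and $|A|$ equals $M_1\log2^{n/d}$ and $2M_2\log2^{1/d}$ respectively.

\mysection{The case of a small derivative}\label{ssmall}
Define linear forms on $\RR^d$ and on $\bigwedge^2\RR^d$ by
$$
\ell_x(z)=\vv f'(x)\cdot\vv z,\qquad
\ell_x(z\wedge w)=z_0\,\ell_x(w)-w_0\,\ell_x(z).
$$
If $z=g_tu(\vv f(x))a$ with $a$ fixed, then $dz_0/dx=2^t\ell_x(z)$.
Thus the first form is a normalised derivative and the second is a
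normalised Wronskian.

\begin{lemma}\label{lsmall}
Let $r\in\{1,2\}$ and $D=\binom dr$. Let $2^{-t/(2d)}\le\eta\le1$ and
$M>0$. The probability that the lattice $\bigwedge^r\Lambda_t(x)$
contains a non-zero vector $\omega$ with
$$
\|\omega\|\le M,\qquad|\ell_x(\omega)|\le M\eta
$$
is $\ll(M^D\eta)^\beta$.
\end{lemma}

For $r=1$ this follows from \cite[Theorem~1.4]{BKM}. We prove both
cases together, using the following form of \cite[Proposition~3.2 and
Theorem~5.2]{KM}.

\begin{theorem}[Kleinbock and Margulis]\label{thKM}
Let $h:\RR\to SL_D(\RR)$ be a polynomial map, $J$ a bounded interval
and $0<\varrho\le1/D$. Suppose that $\sup_{x\in
J}\|h(x)w\|\ge\varrho$ for every non-zero $w=w_1\wedge\dots\wedge w_j$
with $w_i\in\ZZ^D$ and $1\le j\le D$. Then for all $\ve>0$
$$
|\{x\in J:\lambda_1(h(x)\ZZ^D)<\ve\}|\le C(\ve/\varrho)^{\beta}|J|,
$$
where $C,\beta>0$ depend only on $D$ and on a bound for the degree
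of $h$.
\end{theorem}

For $0<j<D$ the space $V_j=\bigwedge^j(\bigwedge^r\RR^d)$ has a basis
of vectors $e_{S_1}\wedge\dots\wedge e_{S_j}$, where $S_1,\dots,S_j$
are $r$-element subsets of $\{0,\dots,n\}$. If exactly $b$ of these
subsets contain $0$, then $g_t$ multiplies the vector by
$2^{t(b-rj/d)}$. Let $\pi$ be the coordinate projection onto the span
of the basis vectors with $b>rj/d$. Then
\begin{equation}\label{expand}
\|g_tw\|\ge2^{t/d}\|\pi w\|\qquad(w\in V_j).
\end{equation}
The next lemma is an analogue for formal curves, in the
representations $V_j$, of the linear expansion property in
\cite{Shah}.

\begin{lemma}\label{lflat}
Let $w\in V_j$ be the exterior product of a basis of a subspace
$E\subset\bigwedge^r\RR^d$ of dimension $j$, where $0<j<D$. Then the
function $\pi(u(\vv f(x))w)$ has a non-zero Taylor series at every
point $x_0\in I$.
\end{lemma}

\begin{proof}
We extend scalars to the field $F=\RR((v))$ of formal Laurent series.
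Let $\gamma(v)$ be the Taylor series of $(1,\vv f(x_0+v))$, regarded
as a linear form on $F^d$. Restrict to $E$ the forms
$\gamma(v)\wedge\psi$, where $\psi\in\bigwedge^{r-1}(F^d)^*$, and let
$b$ be the dimension of the resulting space. This space is spanned by
the coordinates of $u(\vv f)\omega$ indexed by sets containing $0$,
viewed as functions of $\omega\in E$. Choose $b$ independent ones among
them and complete these to $j$ independent coordinates. We obtain a
non-zero coordinate of $u(\vv f)w$ in which $b$ of the sets contain
$0$. It therefore suffices to show that $b>rj/d$.

Put $\gamma_i=\gamma(iv)$ for $1\le i\le d+1$. The substitution
$v\mapsto iv$ is an automorphism of $F$ over $\RR$, so each $\gamma_i$
gives the same number $b$. Any $d$ of the $\gamma_i$ are linearly
independent. Indeed, the coefficient of $v^{d(d-1)/2}$ in their
determinant is a non-zero multiple of the product of a Vandermonde
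determinant and the determinant in (\ref{curve}).

For an $r$-element set $S\subset\{1,\dots,d\}$ let
$\gamma_S=\bigwedge_{i\in S}\gamma_i$. Call a family of $j$ such sets
{\sl basic}\/ if the corresponding forms $\gamma_S$ are independent on
$E$. Basic families exist, and each index $i$ lies in at most $b$
members of a basic family. Counting incidences gives $rj\le db$.

Suppose that $rj=db$. Then each index lies in exactly $b$ members of
every basic family, so two basic families cannot differ in just one
member. Fix a basic family. By the exchange lemma, $\gamma_S$ vanishes
on $E$ for every $S$ outside it. Hence $E$ is a coordinate subspace
with respect to the basis $v_1,\dots,v_d$ of $F^d$ dual to
$\gamma_1,\dots,\gamma_d$. The Lie algebra $\mathfrak
s\subset\mathfrak{gl}_d(F)$ of endomorphisms that preserve $E$
therefore contains every $v_i\otimes\gamma_i$.

The same argument applies with $\gamma_i$ replaced by $\gamma_{d+1}$.
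In the new dual basis the vector corresponding to $\gamma_{d+1}$ is
proportional to $v_i$, so $v_i\otimes\gamma_{d+1}\in\mathfrak s$. All
coefficients of $\gamma_{d+1}$ in the basis $\gamma_1,\dots,\gamma_d$
are non-zero. Taking the bracket with $v_k\otimes\gamma_k$ we get
$v_i\otimes\gamma_k\in\mathfrak s$ for all $k\ne i$. Thus $\mathfrak
s=\mathfrak{gl}_d(F)$, which contradicts the irreducibility of
$\bigwedge^rF^d$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lsmall}]
We may assume that $t$ is large. Indeed, for bounded $t$ the event is
empty if $M$ is small, and the estimate is trivial otherwise.

By Lemma~\ref{lflat} and compactness there is an integer $l\ge1$ with
the following property. For every $x\in I$ and every decomposable unit
vector $w\in V_j$, some derivative of $\pi(u(\vv f(x))w)$ of order at
most $l$ has norm $\gg1$. Taylor's formula then gives
\begin{equation}\label{sup}
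\sup_{x\in J}\|\pi(u(\vv f(x))w)\|\gg|J|^l\,\|w\|
\end{equation}
for all sufficiently short intervals $J\subset I$ and all decomposable
$w\in V_j$.

Let
$$
K_xz=(z_0,\ell_x(z),z_2,\dots,z_n).
$$
By (\ref{curve}), $\det K_x=1$. The number $\ell_x(\omega)$ is the
coordinate of $K_x\omega$ at $e_1$ if $r=1$, and at $e_0\wedge e_1$ if
$r=2$. Let $B_\eta\in SL_D(\RR)$ multiply this coordinate by
$\eta^{1/D-1}$ and the others by $\eta^{1/D}$. Put
$$
h(x)=B_\eta\,{\textstyle\bigwedge^r}\big(K_xg_tu(\vv f(x))\big).
$$
On the event in question, $\lambda_1(h(x)\ZZ^D)\ll M\eta^{1/D}$.

Divide $I$ into intervals $J$ of length $\asymp2^{-t/(2dl)}$. For a
non-zero decomposable integer vector $w\in V_j$, (\ref{expand}) and
(\ref{sup}) give
$$
\sup_{x\in J}\|h(x)w\|\gg\eta\,2^{t/d}|J|^l\gg1 .
$$
For $j=D$ the same bound holds because $\det h=1$.

Let $\tilde h$ be defined like $h$, with $\vv f$ replaced (also in
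$K_x$) by its Taylor polynomial of degree $4dl+1$ at a point of $J$.
This is a polynomial map into $SL_D(\RR)$ of bounded degree. On $J$
the replacement changes $\vv f$ and $\vv f'$ by $O(2^{-2t})$. Since
$g_tu(\vv y)g_t^{-1}=u(2^t\vv y)$, we have
$$
\tilde h(x)h(x)^{-1}=\Id+O(\eta^{-1}2^{-t})\qquad(x\in J).
$$
So Theorem~\ref{thKM} applies to $\tilde h$ with $\varrho\gg1$, and
$\lambda_1(\tilde h(x)\ZZ^D)\ll M\eta^{1/D}$ on our event. Summation
over $J$ completes the proof.
\end{proof}

We record what Lemma~\ref{lsmall} says about the boxes
$$
Q_i(H)=\{z:|z_i|\le H,\ |z_k|\le1\text{ for }k\ne i\}.
$$
Define a lattice $\cL_t(x)$ and a pair of indices $(i,j)$ by
\begin{equation}\label{cases}
\begin{array}{lll}
\cL_t(x)=K_x\Lambda_t(x),&(i,j)=(0,1)&\text{in the dual case},\\[0.5ex]
\cL_t(x)=(K_x\Lambda_t(x))^*,&(i,j)=(1,0)&\text{in the simultaneous case}.
\end{array}
\end{equation}

\begin{lemma}\label{lbox}
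Let $H=2^s$ with $s\le t/(2d)$. In both cases, outside a set of
probability $\ll H^{-\beta}$,

{\rm(a)} $\cL_t(x)$ has no non-zero point in $H^{1/(2d)}Q_j(1/H)$;

{\rm(b)} $\cL_t(x)$ has $d$ linearly independent points in
$H^{-1/(2d)}Q_i(H)$.
\end{lemma}

\begin{proof}
We may assume that $H$ is large. Consider the lattices
$$
g_s^{-1}K_x\Lambda_t(x)=K_x\Lambda_{t-s}(x)\qquad\text{and}\qquad
B_{1/H}K_x\Lambda_t(x),
$$
where $B_{1/H}$ is taken for $r=1$. By Lemma~\ref{lsmall}, with
$\eta=1$ and $\eta=1/H$ respectively, both have $\lambda_1>\ve$
outside a set of probability $\ll\ve^\beta$. Take
$\ve=H^{-1/(4dn)}$. By (\ref{mink}), all minima of these two lattices
and of their duals then lie strictly between $H^{-1/(2d)}$ and
$H^{1/(2d)}$.

The maps $g_s^{-1}$ and $B_{1/H}^{-1}$ take $Q_0(H)$ and $Q_1(H)$
respectively to $H^{1/d}[-1,1]^d$. Their inverses take $Q_0(1/H)$ and
$Q_1(1/H)$ to $H^{-1/d}[-1,1]^d$. This gives (b) and (a).
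\end{proof}

\mysection{The case of a big derivative}\label{sbig}
Here we compute the mean number of lattice points that cross a given
set with a speed that is not too small. Treating big and small
derivatives separately is standard in the convergence theory
\cite{BKM,Ber02,Ber05}. The local linearisation of the curve is close
to that in \cite{BY}.

Fix $C>0$ and a smooth map $x\mapsto R_x$ from $I$ to $SL_d(\RR)$. For
a Borel set $\Omega\subset[-C,C]^d$ let $X(x)$ be the number of
non-zero points of $\Gamma_t(x)$ in $R_x\Omega$. If $\theta\ne0$ in
the simultaneous case, we require that $R_x=\Id$ and
$\Omega\subset\{z_0\ge1/2\}$. Denote by $\Omega^{+\delta}$ the
$\delta$-neighbourhood of $\Omega$, and by $\Omega^{-\delta}$ the set
of points whose $\delta$-neighbourhood lies in $\Omega$.

\begin{lemma}\label{lmean}
Let $H=2^s$ with $s\le t/(2d)$, and let $\delta=H^{-1/(4d)}$. There
are a function $X^\flat$ with $0\le X^\flat\le X$ and a union $\cG$ of
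cells of level $t-s$ such that
$$
\PP(X^\flat\ne X)+\PP(I\setminus\cG)\ll H^{-\beta},
$$
and on $\cG$ we have $X\ll H$ and
$$
|\Omega^{-\delta}|-O(\delta)\le\EE_{t-s}X^\flat\le|\Omega^{+\delta}|+O(\delta).
$$
The constants do not depend on $\Omega$.
\end{lemma}

\begin{proof}
For bounded $H$ we can take $\cG=\emptyset$, so let $H$ be large.
Multiply both $\Gamma_t(x)$ and $R_x$ by $K_x$ in the dual case, and
by the inverse transpose of $K_x$ in the simultaneous case. This
changes neither $X$ nor the coordinate $z_0$, and we keep the same
notation. Now $\Gamma_t(x)$ is the lattice $\cL_t(x)$ of
(\ref{cases}) or a translate of it.

Let $\eta$ be the power of $2$ with $\delta\le\eta<2\delta$. Let
$X^\flat$ count those points counted by $X$ for which $|z_j|\ge\eta$.
Lemma~\ref{lbox}(a), with $1/\eta$ in place of $H$, shows that
$\PP(X^\flat\ne X)\ll H^{-\beta}$ when $\Gamma_t=\cL_t$. In the
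remaining case $j=0$ and $z_0\ge1/2$, so that $X^\flat=X$.

Let $\cG$ be the union of those cells $J$ of level $t-s$ that contain
a point $x_J$ satisfying Lemma~\ref{lbox}(b). Then
$\PP(I\setminus\cG)\ll H^{-\beta}$. Fix such a cell and write
$x=x_J+2^{-t}h$. Here $h$ runs over an interval $\cH$ of length $H$
containing $0$. We have
$$
2^t(\vv f(x)-\vv f(x_J))=h\vv f'(x_J)+O(H^22^{-t}),
$$
and $H^22^{-t}\le1/H$. Consequently, with $\Gamma=\Gamma_t(x_J)$,
\begin{equation}\label{shear}
\Gamma_t(x)=(\Id+O(1/H))\,S_h\Gamma,\qquad S_hz=z\pm hz_je_i,
\end{equation}
where the sign is $+$ in the dual case and $-$ in the simultaneous
case.

By the choice of $x_J$, the lattice $\cL_t(x_J)$ has a fundamental
domain $\cF\subset d\delta^2Q_i(H)$. The sets $z+\cF$ with
$z\in\Gamma$ have measure $1$ and tile $\RR^d$. Every $z\in\Gamma$
that contributes to $X$ on $J$ lies in a bounded multiple of $Q_i(H)$.
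Comparing volumes we get $X\ll H$ on $J$.

Let $z\in\Gamma$ with $|z_j|\ge\eta/2$, and let $z'\in z+\cF$. Define
$h'=h'(h)$ by requiring that $S_hz$ and $S_{h'}z'$ have the same
$i$-th coordinate. We have $|z_i-z_i'|\ll\delta^2H$, while the other
coordinates of $z-z'$ are $O(\delta^2)$. Hence $h\mapsto h'$ is affine
with slope $1+O(\delta)$, and
$$
|h-h'|\ll\delta H,\qquad\|S_hz-S_{h'}z'\|\ll\delta^2
$$
whenever $h$ or $h'$ lies in $\cH$.

Let $\cH^+$ and $\cH^-$ be obtained by lengthening and shortening
$\cH$ at both ends by a large constant multiple of $\delta H$. Put
$$
B^+=R_{x_J}\Omega^{+\delta},\qquad
B^-=R_{x_J}\Omega^{-\delta}\cap\{|z_j|\ge2\eta\}.
$$
The error in (\ref{shear}) and the difference $R_x-R_{x_J}$ are both
$O(\delta^2)$. Therefore, if $z$ contributes to $X^\flat(x)$, then
$h'\in\cH^+$ and $S_{h'}z'\in B^+$. Conversely, if $h'\in\cH^-$ and
$S_{h'}z'\in B^-$, then $h\in\cH$ and $z$ contributes to $X^\flat(x)$.
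So the measure $G(z)$ of the set of $h\in\cH$ for which $z$
contributes satisfies
$$
(1-O(\delta))\int_{\cH^-}1_{B^-}(S_{h'}z')\,dh'\le G(z)\le
(1+O(\delta))\int_{\cH^+}1_{B^+}(S_{h'}z')\,dh'.
$$
This also holds when $|z_j|<\eta/2$, since then $G(z)$ and the left
side vanish. Integrate over $z'\in z+\cF$ and sum over $z\in\Gamma$.
As $S_{h'}$ preserves volume, we obtain
$$
(1-O(\delta))H|B^-|\le\int_{\cH}X^\flat\,dh\le(1+O(\delta))H|B^+|.
$$
Finally, $|B^+|=|\Omega^{+\delta}|$ and
$|B^-|\ge|\Omega^{-\delta}|-O(\delta)$.
\end{proof}

Take $s=\lfloor t/(2d)\rfloor$ in Lemma~\ref{lmean}. Markov's
inequality gives
$$
\PP(X\ge1)\le|\Omega^{+\delta}|+O(2^{-\beta t}),\qquad
\delta\ll2^{-t/(8d^2)}.
$$
We apply this to a cube, to the set $K_x^{-1}(\ve Q_1(\xi))$, and to a
neighbourhood of $\partial A$. For $0<\ve,\xi\le1$ the results are
\begin{equation}\label{one}
\PP(\lambda_1(\Lambda_t)\le\ve)+\PP(\lambda_1(\Lambda_t^*)\le\ve)
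\ll\ve^d+2^{-\beta t},
\end{equation}
\begin{equation}\label{slow}
\PP\big(\exists\,z\in\Lambda_t(x)\setminus\{0\}:\|z\|\le\ve,\ |\ell_x(z)|\le\xi\ve\big)
\ll\xi\ve^d+2^{-\beta t},
\end{equation}
\begin{equation}\label{bdry}
\PP\big(\Gamma_t(x)\text{ has a point within }\ve\text{ of }\partial A\big)
\ll\ve+2^{-\beta t}.
\end{equation}
In deriving (\ref{bdry}) we may assume that $\ve\le1/2$, so that the
neighbourhood is an admissible set $\Omega$ and does not contain $0$.

\mysection{The case of several short vectors}\label{smany}
Our goal here is the following tail estimate.

\begin{lemma}\label{ltail}
There is a $p_0>2$ such that $\PP(\alpha(\Lambda_t)>R)\ll R^{-p_0}$
for $1\le R\le2^{\kappa t}$.
\end{lemma}

If $\alpha(\Lambda_t)>R\ge1$, then $\lambda_1\cdots\lambda_r<1/R$ for
some $1\le r\le n$. By (\ref{mink}) this implies both
$\lambda_1(\Lambda_t)<R^{-1/r}$ and $\lambda_1(\Lambda_t^*)\ll
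R^{-1/(d-r)}$. Hence (\ref{one}) gives
\begin{equation}\label{rank}
\PP(\lambda_1\cdots\lambda_r<1/R)\ll R^{-d/\min(r,d-r)}+2^{-\beta t}.
\end{equation}
In particular,
\begin{equation}\label{weak}
\PP(\alpha(\Lambda_t)>R)\ll R^{-2}+2^{-\beta t}\qquad(R>0).
\end{equation}
The exponent in (\ref{rank}) exceeds $2$ unless $r=d/2$. To deal with
this value of $r$ we show that a short vector is rarely accompanied
by a second one.

\begin{lemma}\label{ltwo}
There is a $\beta_1>0$ such that
$\PP(\lambda_2(\Lambda_t)\le\ve)\ll\ve^{d+\beta_1}$ for $2^{-\kappa
t}\le\ve\le1$.
\end{lemma}

\begin{proof}
Fix $\beta\le1$ for which Lemma~\ref{lsmall}, (\ref{slow}) and
(\ref{weak}) hold. Put
$$
\xi=\ve^{d\beta/4},\qquad s=\lceil d\log_2(1/\ve)\rceil,\qquad t'=t-s.
$$
We may assume that $t$ is large. If $\kappa$ is small enough, then
$$
t'\ge t/2,\qquad\ve^d\ge2^{-t'/(2d)},\qquad2^{-\beta t'}\le\ve^{2d}.
$$
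The event in (\ref{slow}) has probability $\ll\xi\ve^d$. Let $W$ be
the set of $x$ outside this event with $\lambda_2(\Lambda_t(x))\le\ve$.

Take $x\in W$, and let $a,b\in\ZZ^d$ correspond to two independent
vectors of $\Lambda_t(x)$ of norm at most $\ve$. For $x'$ in the cell
$J$ of level $t'$ containing $x$ put
$$
z(x')=g_{t'}u(\vv f(x'))a,\qquad w(x')=g_{t'}u(\vv f(x'))b .
$$
The last $n$ coordinates of these vectors do not depend on $x'$ and
are bounded. Moreover,
\begin{equation}\label{atx}
|z_0(x)|\le\ve^d,\qquad|w_0(x)|\le\ve^d,\qquad|\ell_x(z)|\ge\xi .
\end{equation}
Put $h=2^{t'}(x'-x)$, so that $|h|\le1$. Taylor's formula at $x'$
gives
$$
z_0(x')=h\,\ell_{x'}(z)+O(\ve^d),\qquad w_0(x')=h\,\ell_{x'}(w)+O(\ve^d).
$$
So $z(x')$ and $w(x')$ are bounded, and the non-zero vector
$\omega=z(x')\wedge w(x')$ satisfies $|\ell_{x'}(\omega)|\ll\ve^d$.
This holds throughout $J$. Let $\cE$ be the union of the cells of
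level $t'$ that meet $W$. Lemma~\ref{lsmall} with $r=2$ now shows that
$$
\PP(\cE)\ll\ve^{d\beta}=\xi^4 .
$$

Fix a cell $J\subset\cE$ and any $x'\in J$. Since $z(x')$ is bounded,
only $\ll\alpha(\Lambda_{t'}(x'))$ vectors $a$ can arise from points
$x\in W\cap J$. For each of them the derivative of $z_0$ is at least
$2^{t'}\xi/2$ in absolute value on all of $J$. By (\ref{atx}), each
$a$ accounts for a proportion $\ll\ve^d/\xi$ of $J$. Averaging over
$x'$ and using (\ref{weak}), we get
\begin{align*}
\PP(W)&\ll\EE\Big(1_\cE\min\big\{1,\ve^d\xi^{-1}\alpha(\Lambda_{t'})\big\}\Big)\\
&=\frac{\ve^d}{\xi}\int_0^{\xi/\ve^d}\PP\big(\cE\cap\{\alpha(\Lambda_{t'})>R\}\big)\,dR\\
&\ll\frac{\ve^d}{\xi}\int_0^\infty\min\{\xi^4,R^{-2}\}\,dR+2^{-\beta t'}
\ll\xi\ve^d .
\end{align*}
The lemma follows with $\beta_1=d\beta/4$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{ltail}]
In view of (\ref{rank}), only the event
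$\lambda_1\cdots\lambda_r<1/R$ with $r=d/2$ remains. Here $r\ge2$. Let
$\vartheta>0$ be small. On this event either $\lambda_1\le
R^{-(2+\vartheta)/d}$, or
$$
\lambda_2\le\lambda_r\le R^{-1}\lambda_1^{-(r-1)}\le R^{-2/d+\vartheta/2}.
$$
For $R\le2^{\kappa t}$ with $\kappa$ small, (\ref{one}) and
Lemma~\ref{ltwo} bound the two probabilities by constant multiples of
$$
R^{-2-\vartheta}\qquad\text{and}\qquad R^{-(2/d-\vartheta/2)(d+\beta_1)}.
$$
Both exponents exceed $2$ when $\vartheta$ is small enough.
\end{proof}

\mysection{Approximation by a martingale}\label{smart}
Fix $\kappa\le1/d$ as in Lemma~\ref{ltail} and put
$$
Z_k=\min\{X_k,2^{\kappa k}\}-|A| .
$$
Fix also $2<p<p_1<p_0$, and write $\|\cdot\|_p$ for the norm in
$L^p(\PP)$. Since $X_k\ll\alpha(\Lambda_k)$, Lemma~\ref{ltail} gives
\begin{equation}\label{moment}
\sup_k\|Z_k\|_{p_1}<\infty,\qquad\PP(Z_k\ne X_k-|A|)\ll2^{-\kappa k}.
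\end{equation}

\begin{lemma}\label{lmix}
For $0\le s\le k$ we have
$$
\|\EE_{k-s}Z_k\|_p+\|Z_k-\EE_{k+s}Z_k\|_p\ll2^{-\beta s}.
$$
\end{lemma}

\begin{proof}
By (\ref{moment}) and H\"older's inequality it is enough to prove this
for the $L^1$ norms. We may assume that $k$ is large.

Let $s\le\kappa k/2$, and apply Lemma~\ref{lmean} with $t=k$,
$\Omega=A$ and $R_x=\Id$. On $\cG$ we have $X_k\ll2^s$, so that
$Z_k=X_k-|A|$ there. Also $|A^{\pm\delta}|=|A|+O(\delta)$. Let $B$ be
the union of $I\setminus\cG$ and $\{X^\flat\ne X_k\}$. Then
$$
\|\EE_{k-s}Z_k\|_1\ll\delta+\EE\big((|Z_k|+1)1_B\big)
\ll\delta+\PP(B)^{1/2}\ll2^{-\beta s}.
$$
The left side does not increase with $s$. So the estimate extends to
all $s\le k$ with a smaller $\beta$.

Next suppose that $X_k$ is not constant on a cell $J$ of level $k+s$.
Then some point of $\Gamma_k(x)$ meets $\partial A$ as $x$ runs over
$J$. This point moves by $O(2^{-s})$ on $J$, so it stays within
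$O(2^{-s})$ of $\partial A$. By (\ref{bdry}), the union of such cells
has probability $\ll2^{-s}+2^{-\beta k}$. The function
$Z_k-\EE_{k+s}Z_k$ vanishes outside this union, and the
Cauchy--Schwarz inequality completes the proof.
\end{proof}

For $j\ge1$ put $\Delta_j=\EE_j-\EE_{j-1}$. Lemma~\ref{lmix} gives
\begin{equation}\label{proj}
\|\Delta_jZ_k\|_p\ll2^{-\beta|j-k|}\qquad(1\le j\le2k).
\end{equation}
Therefore the series
$$
D_j=\sum_{k\ge j/2}\Delta_jZ_k
$$
define a sequence of martingale differences that is bounded in $L^p$.
By Lemma~\ref{lmix} with $s=k$, the function $Z_k$ differs from
$\sum_{j=1}^{2k}\Delta_jZ_k$ by $O(2^{-\beta k})$ in $L^p$. Moreover,
the sum of (\ref{proj}) over the pairs $(j,k)$ with exactly one member
in a given interval is bounded. Hence
\begin{equation}\label{approx}
\Big\|\sum_{a<k\le b}Z_k-\sum_{a<j\le b}D_j\Big\|_p\ll1
\end{equation}
uniformly in the integers $0\le a<b$.

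Since $p>2$, any sequence $(Y_K)$ bounded in $L^p$ is almost surely
$o(\sqrt K)$, by the Borel--Cantelli Lemma. So (\ref{moment}) and
(\ref{approx}) imply that almost surely
\begin{equation}\label{as}
X_K=o(\sqrt K),\qquad
\sum_{k=0}^{K-1}X_k=K|A|+\sum_{j=1}^KD_j+o(\sqrt K).
\end{equation}

The inequalities of Doob and Burkholder (see \cite[Chapter~2]{HH})
give
$$
\Big\|\max_{K\le2^l}\Big|\sum_{j=1}^KD_j\Big|\,\Big\|_p\ll2^{l/2}.
$$
For each $\ve>0$ the probability that this maximum exceeds
$\ve\sqrt{l\,2^l}$ is $O(l^{-p/2})$, which is summable. Thus
$\sum_{j\le K}D_j=o(\sqrt{K\log K})$ almost surely. Now
Theorem~\ref{th2} follows from (\ref{dani}), (\ref{as}) and the
monotonicity of $N_\nu$.

\mysection{The variance}\label{svar}
For $\nu=3$ we now let $\theta$ be random, and include it in the
conditioning in $\EE_k$. All estimates above were uniform in $\theta$,
so they remain valid.

Let $\mathcal X$ be the space of unimodular lattices in $\RR^d$ if
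$\nu=1,2$, and the space of their translates if $\nu=3$. Let $\mu$ be
its invariant probability measure. We have $\Gamma_{k+1}=g\Gamma_k$,
where $g=g_1$ in the dual case and $g=g_1^{-1}$ in the simultaneous
case. The subgroups expanded and contracted by $g$ generate
$SL_d(\RR)$, respectively $SL_d(\RR)\ltimes\RR^d$. So $g$ is ergodic
on $(\mathcal X,\mu)$ by Mautner's lemma. We need the following
special case of \cite[Theorem~1.4]{SY}.

\begin{theorem}[Shah and Yang]\label{thSY}
Let $\vv f$ be a $C^\infty$ curve satisfying\/ {\rm(\ref{curve})}. As
$t\to\infty$, the distribution of $\Lambda_t(x)$ converges weakly to
the invariant probability measure on the space of unimodular lattices.
\end{theorem}

It follows that the distribution of $\Gamma_k$ converges to $\mu$ in
all three cases. For $\nu=1$ this is because duality preserves $\mu$.
For $\nu=3$ fix $x$ and regard $\Gamma_k$ as a random point of the
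torus $\RR^d/\Lambda_k(x)^*$. Its Fourier coefficient at the frequency
$w=g_ku(\vv f(x))(a_0,\vv a)$ is the mean of $e^{-2\pi i\vv
a\cdot\theta}$. This vanishes unless $\vv a=0$, and so it vanishes for
$0<\|w\|<2^{nk/d}$. The point therefore becomes equidistributed in the
torus, uniformly for $\Lambda_k(x)$ in a compact set, which gives the
claim.

For an integer $L\ge1$ let $A_L$ be the union of the disjoint sets
$g^{-k}A$, $1\le k\le L$, and put
$$
\Phi_L(\Gamma)=\big(\#(\Gamma\cap A_L)-L|A|\big)^2 .
$$
The set $\partial A_L$ has measure zero and does not contain $0$. By
Siegel's mean value formula, $\Phi_L$ is continuous $\mu$-almost
everywhere.

\begin{lemma}\label{lrog}
The integrals $\int\Phi_L\,d\mu$ are finite, and
$L^{-1}\int\Phi_L\,d\mu\to\sigma^2$ as $L\to\infty$. Here $\sigma^2$
equals $\rho|A|$, $2\rho|A|$ and $|A|$ for $\nu=1$, $2$ and $3$
respectively.
\end{lemma}

\begin{proof}
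This is the usual computation, cf.\ \cite{DFV,BG}. For $\nu=3$ we
average over the translation and apply Siegel's formula. The mean
number of ordered pairs of distinct points in $A_L$ is then
$\int|A_L\cap(A_L-z)|\,dz=|A_L|^2$. Hence
$\int\Phi_L\,d\mu=|A_L|=L|A|$.

For $\nu=1,2$ the formula of C.~A.~Rogers \cite{Rogers}, valid for
$d\ge3$, states that
$$
\int\Phi_L\,d\mu=\sum_{a,b}|a^{-1}A_L\cap b^{-1}A_L|,
$$
where the sum is over coprime integers $a\ge1$ and $b\ne0$. For $b>0$
the term is at most $\max(a,b)^{-d}L|A|$. By the shape of $A_L$, it
differs from this bound by $O_{a,b}(1)$. The terms with $b<0$ vanish
if $\nu=1$ and repeat those with $b>0$ if $\nu=2$. It remains to use
dominated convergence and the identity
$$
\sum_{a,b\ge1,\ (a,b)=1}\max(a,b)^{-d}=2\sum_{a\ge1}\frac{\varphi(a)}{a^d}-1=\rho,
$$
where $\varphi$ is Euler's function.
\end{proof}

\begin{lemma}\label{lvar}
As $K\to\infty$, $K^{-1}\sum_{j=1}^KD_j^2\to\sigma^2$ in $L^1$.
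\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{ergodic}
\frac1K\sum_{k<K}\Phi(\Gamma_k)\to\int\Phi\,d\mu\quad\text{in }L^1
\end{equation}
for every bounded function $\Phi$ on $\mathcal X$ that is continuous
almost everywhere. Put $\Phi^{(l)}=|l^{-1}\sum_{i<l}\Phi\circ
g^i-\int\Phi\,d\mu|$. The $L^1$ distance between the two sides of
(\ref{ergodic}) is at most
$$
\frac1K\sum_{k<K}\EE\,\Phi^{(l)}(\Gamma_k)+O(l/K).
$$
By equidistribution this tends to $\int\Phi^{(l)}d\mu$. By the mean
ergodic theorem the last integral tends to $0$ as $l\to\infty$, and
(\ref{ergodic}) follows.

Now fix $L$ and put
$$
W_k=Z_{k+1}+\dots+Z_{k+L},\qquad Y_k=D_{k+1}+\dots+D_{k+L}.
$$
By (\ref{moment}), the sequence $W_k^2$ is uniformly integrable, and
$W_k^2=\Phi_L(\Gamma_k)$ with probability tending to $1$. Apply
(\ref{ergodic}) to $\min\{\Phi_L,R\}$ and let $R\to\infty$. We get
\begin{equation}\label{blocks}
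\frac1K\sum_{k<K}W_k^2\to\int\Phi_L\,d\mu\quad\text{in }L^1 .
\end{equation}

By orthogonality $\|Y_k\|_2\ll\sqrt L$, and by (\ref{approx})
$\|W_k-Y_k\|_2\ll1$. Hence
\begin{equation}\label{compare}
\|W_k^2-Y_k^2\|_1\ll\sqrt L,
\end{equation}
with a constant independent of $k$ and $L$.

For fixed $l\ge1$ the products $D_jD_{j+l}$ form a sequence of
martingale differences that is bounded in $L^{p/2}$. Since $p/2>1$,
their Ces\`aro means tend to $0$ in $L^1$. Expanding $Y_k^2$ we
therefore find that
$$
\frac1K\sum_{k<K}Y_k^2-\frac LK\sum_{j=1}^KD_j^2\to0\quad\text{in }L^1 .
$$
Together with (\ref{blocks}) and (\ref{compare}) this gives
$$
\limsup_{K\to\infty}\Big\|\frac1K\sum_{j=1}^KD_j^2-\frac1L\int\Phi_L\,d\mu\Big\|_1\ll L^{-1/2}.
$$
Let $L\to\infty$ and use Lemma~\ref{lrog}.
\end{proof}

The last tool is the invariance principle for martingales
\cite[Theorem~3.2]{McLeish}.

\begin{theorem}[McLeish]\label{thMc}
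Let $(D_j)$ be a sequence of martingale differences. Suppose that
$K^{-1/2}\max_{j\le K}|D_j|\to0$ in $L^2$ and that $K^{-1}\sum_{j\le
K}D_j^2\to\sigma^2>0$ in probability. Then the random functions
$\tau\mapsto(\sigma^2K)^{-1/2}\sum_{j\le\tau K}D_j$ converge in
distribution in $D[0,1]$ to the standard Brownian motion.
\end{theorem}

The first condition holds because $\|\max_{j\le K}|D_j|\|_p\ll
K^{1/p}$, and the second is Lemma~\ref{lvar}. By (\ref{as}), the
conclusion carries over to the partial sums of $X_k-|A|$. We pass to
$N_\nu$ by (\ref{dani}). The intermediate values of $T$ are covered by
monotonicity and the first relation in (\ref{as}). The values of $|A|$
and $\sigma^2$ found above give the mean $M_\nu\log T$ and the
variance $\sigma_\nu^2\log T$. In view of Section~\ref{sred},
Theorem~\ref{th1} is proved.

\mysection{Concluding remarks}
The supremum norm in the definition of $N_\nu$ can be replaced by the
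Euclidean norm without any change in the proofs. Only the volumes
$M_\nu$ are affected, and the ratios $\sigma_\nu^2/M_\nu$ stay the
same.

\smallskip

{\textsf{Integral polynomials.}} Let $x$ be uniformly distributed in
$[-\frac12,\frac12]$. Consider the number of pairs $\pm P$ of non-zero
integral polynomials of degree at most $n$ and height $H(P)<T$ such
that
$$
|P(x)|<cH(P)^{-n}.
$$
If $|P(x)|<1$, the height of $P$ is attained by a coefficient other
than the constant term. So this number differs by $O(1)$ from $N_2(T)$
at $\vv y=(x,\dots,x^n)$. By Theorem~\ref{th1} it is asymptotically
normal with mean $2^nnc\log T$ and variance $2^nnc\rho\log T$.

\smallskip

{\textsf{Further questions.}} We have treated only the critical
approximating functions $cq^{-1/n}$ and $c\|\vv a\|^{-n}$, with equal
weights. Theorem~\ref{thSY} has no rate, so the proof gives no rate of
convergence in Theorem~\ref{th1}. It also gives Lemma~\ref{lvar} in
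the mean but not almost everywhere. For this reason the following
sharpening of Theorem~\ref{th2} is not proved here.

{\sc Conjecture.} For $\nu=1,2$, almost every point of a
non-degenerate manifold satisfies
$$
\limsup_{T\to\infty}\frac{N_\nu(T)-M_\nu\log T}{\sqrt{2\log T\,\log\log\log T}}=\sigma_\nu .
$$

\end{document}
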